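\documentclass[12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\renewcommand\theenumi{\roman{enumi}}
\renewcommand\labelenumi{(\theenumi)}
\newcommand\Q{\mathbb{Q}}
\newcommand\bbP{\mathbb{P}}
\newcommand\calO{\mathcal{O}}
\newcommand\calE{\mathcal{E}}
\newcommand\calF{\mathcal{F}}
\newcommand\calR{\mathcal{R}}
\newcommand\pH{{}^{\mathrm p}\!H}
\newcommand\pD{{}^{\mathrm p}\!D}
\newcommand\IC{\mathrm{IC}}
\newcommand\WM{\mathrm{WM}}
\newcommand\HL{\mathrm{HL}}
\newcommand\DT{\mathrm{DT}}
\newcommand\Sp{\mathrm{Sp}}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\im{im}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Spec{Spec}

\title{Hard Lefschetz and the weight-monodromy conjecture}
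\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We prove that the weight-monodromy conjecture over $p$-adic fields is
equivalent to the relative hard Lefschetz theorem in mixed
characteristic, and also to the decomposition theorem in mixed
characteristic. Unconditionally, we obtain both theorems for arithmetic
threefolds, and relative hard Lefschetz for semistable arithmetic
fourfolds.
\end{abstract}

\section*{Introduction}

Let $\calO$ be the ring of integers of a finite extension of $\Q_p$,
and let $f\colon X\to Y$ be a projective morphism of $\calO$-schemes of
finite type, with $X$ integral. Over a field, the complex $Rf_*\IC_X$
satisfies the relative hard Lefschetz theorem and the decomposition
theorem \cite{BBD}. Over $\calO$ neither is known in general. It is
well known that the decomposition theorem would imply Deligne's
weight-monodromy conjecture. Relative hard Lefschetz looks much weaker:
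it concerns only a Chern class, and it is true on the generic fibre.
We show that \emph{the three statements are equivalent} (Theorem
\ref{thm:main} below). In fact the conjecture follows from the
surjectivity of the single map $\pH^{-1}\to\pH^{1}(1)$, for morphisms to
$\Spec\calO$.

In the other direction we keep track of dimensions (Theorem
\ref{thm:forward}), and this has two unconditional consequences:
\begin{itemize}
\item relative hard Lefschetz and the decomposition theorem hold for
  every $f$ if $X$ has relative dimension at most $2$ over $\calO$,
  whatever its singularities;
\item relative hard Lefschetz holds for every $f$ if $X$ is strictly
  semistable of relative dimension $3$.
\end{itemize}
In the second case the weight-monodromy conjecture for $X$ is open. We
do not prove the conjecture here, nor any new case of it.

Our starting point is Scholl's paper \cite{Scholl}. There Deligne's
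monodromy theorem for pure sheaves on curves \cite[1.8.4]{Weil2} and
the Rapoport-Zink spectral sequence are used to pass from the Riemann
hypothesis for hypersurfaces to the general case. The weight-monodromy
conjecture is the missing analogue of Deligne's theorem in mixed
characteristic. It is known in dimension at most $2$ \cite{RZ,deJ}, for
complete intersections in toric varieties \cite{Scholze}, and for some
other classes, such as hyper-K\"ahler varieties \cite{IZ}.

The closest earlier results are the following. M.~Saito \cite{MSaito}
reduced the conjecture to the nondegeneracy of certain pairings.
S.-W.~Zhang \cite[\S1.3]{Zhang} related a Lefschetz property of a piece
of the cohomology of a special fibre to the invariant cycle theorem for
the same model. Purity of nearby cycles is due to Gabber in equal
characteristic \cite[5.1.2]{BB}. In mixed characteristic Hansen and
Zavyalov \cite{HZ} proved it for smooth generic fibres, under a mild
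local hypothesis. Esnault and Kerz \cite{EK} proved it for the sheaf of
vanishing cohomology of a semistable Lefschetz pencil, assuming the
conjecture in lower dimension; Proposition \ref{prop:hyper} is a
relative form of their result.

The proof runs as follows. Assume the conjecture. A failure of purity
in a sheaf of nearby cycles survives in the cohomology of a generic
cyclic cover of a generic linear section, so it cannot occur. Here we
use the familiar exactness of cohomology with a generic Kummer twist.
A comparison of weights then separates horizontal from vertical
supports, and the universal hyperplane argument of \cite[5.4]{BBD}
gives hard Lefschetz.

Conversely, suppose that the conjecture fails for $X$. Hard Lefschetz
for $X$ itself need not detect this. But from an impure class we
construct a cochain $\xi$ in the weight spectral sequence such that
$\xi\otimes\xi$ violates hard Lefschetz on the square. The idea of
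squaring is Deligne's; in his argument it is applied to a bound on
weights, and here to the Lefschetz operator.

\emph{Notations and terminology:} We fix primes $p\ne\ell$, and all
sheaves have coefficients in $\Lambda=\overline{\Q}_\ell$. The letter
$K$ denotes a finite extension of $\Q_p$, with integers $\calO$ and
inertia group $I$. We put $S=\Spec\calO$, with generic point $\eta$ and
closed point $s$. All $S$-schemes are separated and of finite type. For
an $S$-scheme $Y$ we write $j\colon Y_\eta\to Y$ and $i\colon Y_s\to Y$
for the inclusions.

\section{Perverse sheaves and weights}
\label{sec:weights}

A complex $M$ on an $S$-scheme $Y$ lies in $\pD^{\le0}$
(resp.~$\pD^{\ge0}$) if $j^*M[-1]$ and $i^*M$ (resp.~$i^!M$) do. We use
the following facts, largely due to Gabber; see \cite[\S4]{Ill} and
\cite{Ill2}. This $t$-structure is self-dual. Shifted smooth pullback
is $t$-exact, and direct image by an affine morphism is right
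$t$-exact. The functor $\Psi$ of nearby cycles is $t$-exact, and
commutes with proper direct image, smooth pullback, duality and
external products. For $P$ perverse on $Y_\eta$, the complex
$i^*Rj_*P[1]$ has two perverse cohomology sheaves: $(\Psi P)^I$ in
degree $-1$ and $(\Psi P)_I(-1)$ in degree $0$. Consequently
\begin{equation}\label{eq:stalks}
i^*j_{!*}(P[1])=(\Psi P)^I[1],\qquad
i^!j_{!*}(P[1])=(\Psi P)_I(-1)[-1],
\end{equation}
and $i^*$, $i^!$ have perverse amplitudes $[-1,0]$ and $[0,1]$.

Let $f\colon X\to Y$ be a projective $S$-morphism, with $X$ integral
and flat over $S$. (If $X$ is not flat, the results we want are in
\cite{BBD}.) Put $n=\dim X_\eta$ and $\IC_X=j_{!*}(\IC_{X_\eta}[1])$;
this is $\Lambda[n+1]$ when $X$ is regular. Write
\[
C=Rf_*\IC_X,\qquad C^k=\pH^k(C),\qquad j^*C^k=P^k[1].
\]
The amplitude of $i^*$ gives an exact sequence on $Y_{\bar s}$
\begin{equation}\label{eq:T}
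0\to\pH^0(i^*C^k)\to\pH^k(i^*C)\to\Psi P^{k+1}.
\end{equation}
Dually, $\pH^0(i^!C^k)$ is a quotient of $\pH^k(i^!C)$. The two
statements under study are:
\begin{quote}
$\HL(f)$: \emph{If $L$ is the class of a relatively ample line bundle,
then $L^k\colon C^{-k}\to C^k(k)$ is an isomorphism for all $k\ge0$.}

$\DT(f)$: \emph{$C\simeq\bigoplus C^k[-k]$, and each $C^k$ is a direct
sum of intersection complexes of closed integral subschemes of $Y$,
with lisse coefficients.}
\end{quote}
We do not ask that the coefficients be semisimple, since this fails
already for a Tate curve. By Deligne's criterion \cite{Del}, $\HL(f)$
implies the first half of $\DT(f)$.

On the generic fibre both statements hold \cite[6.2.5, 6.2.10]{BBD};
the decomposition by supports is canonical, so it is defined over $K$.
Let $g\colon Z\to Y_\eta$ be projective, with $Z$ smooth of pure
dimension $\nu$. We call a direct summand of $\pH^k(Rg_*\Lambda[\nu])$
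\emph{geometric of weight $\nu+k$, with source $Z$}. Thus
$\IC_{X_\eta}$ and $P^k$ are geometric of weights $n$ and $n+k$, with
source a resolution of $X_\eta$.

If $P$ is geometric then $Q=\Psi P$ is mixed, as one sees by passing to
a semistable alteration. Its weight filtration $W$ does not depend on
the choice of a lift of Frobenius \cite[\S\S1.1--1.2]{HZ}. Let
$N\colon Q\to Q(-1)$ be the logarithm of monodromy. We say that $Q$ is
\emph{monodromy-pure of weight $w$} if the maps
\begin{equation}\label{eq:Nh}
N^h\colon\gr^W_{w+h}Q\to\gr^W_{w-h}Q(-h),\qquad h\ge0,
\end{equation}
are isomorphisms. Then $\ker N$ has weights $\le w$, and $Q/NQ$ has
weights $\ge w$. In general, a simple constituent on $Y_{\bar s}$ of
the kernel or cokernel of one of the maps \eqref{eq:Nh} will be called
a \emph{defect} of $Q$. For $Q=\Psi P$ we always take $w$ to be the
weight of $P$. If $X$ is strictly semistable then $\Psi\Lambda[n]$ is
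monodromy-pure \cite{RZ,TSaito}.

The weight-monodromy conjecture asserts the following for every $d$:
\begin{quote}
$\WM(d)$: \emph{For every $K$ and every smooth proper $K$-scheme $Z$ of
dimension $\le d$, each $H^a(Z_{\bar K})$ is monodromy-pure of weight
$a$.}
\end{quote}
Monodromy-purity passes to direct summands and is unaffected by finite
extension of $K$. So by de Jong's theorem \cite[6.5]{deJ} it is enough
to consider geometrically connected generic fibres of projective
strictly semistable schemes.

\begin{lem}\label{lem:split}
Suppose that $\Psi\IC_{X_\eta}$ is monodromy-pure. If $\Psi P^k$ is
monodromy-pure for a given $k$, then
\[
C^k=j_{!*}(P^k[1])\oplus i_*T^k
\]
with $T^k$ pure of weight $n+k+1$.
\end{lem}

\begin{proof}
By \eqref{eq:stalks}, $i^*\IC_X$ has weights $\le n+1$ and $i^!\IC_X$
has weights $\ge n+1$. Since $f$ is proper, the same bounds hold for
$i^*C$ and $i^!C$. Consider the exact sequence
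\[
(\Psi P^k)^I\to\pH^0(i^!C^k)\to\pH^0(i^*C^k)\to(\Psi P^k)_I(-1).
\]
By the hypothesis, \eqref{eq:T} and its dual, and \cite[5.4.1]{BBD},
its four terms have weights
\[
\le n+k,\qquad\ge n+k+1,\qquad\le n+k+1,\qquad\ge n+k+2.
\]
So the outer maps vanish, and the middle map is an isomorphism of pure
perverse sheaves. Its source and target are the largest subobject and
the largest quotient of $C^k$ supported on $Y_s$. They therefore split
off, and the complement is the intermediate extension of $P^k[1]$.
\end{proof}

The next lemma is Deligne's argument \cite[1.8.4]{Weil2}, which we
recall for completeness.

\begin{lem}\label{lem:DT}
If $\DT(X\to S)$ holds for all $K$ and all projective strictly
semistable $X$, then $\WM(d)$ holds for all $d$.
\end{lem}

\begin{proof}
The hypothesis makes $H^a(X_{\bar s})\to H^a(X_{\bar K})^I$ surjective.
Using alterations, we see that for every smooth projective $Z$ the
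kernel of $N$ on $H^a(Z_{\bar K})$ has weights $\le a$. Write
$\gr^WH^a(Z_{\bar K})$ as a sum of Jordan strings for $N$. A string
whose weights are centred at $a+c$ gives a nonzero vector of weight
$2a+2c$ in the tensor square which is killed by $N$. Applying the bound
to $Z\times Z$ gives $c\le0$, and Poincar\'e duality gives $c\ge0$.
\end{proof}

\section{Nearby cycles}

We first pass from closed points of a generic fibre to the generic
point of the special fibre.

\begin{lem}\label{lem:gauss}
Let $B/S$ be smooth, with geometrically irreducible fibres of dimension
$b$. Let $\calF$ be a lisse sheaf on a dense open $U\subset B_\eta$,
whose stalk at every closed point of $U$ is monodromy-pure of weight
$a$. Then $\Psi\calF[b]$ is monodromy-pure of weight $a+b$ on a dense
open subset of $B_s$.
\end{lem}

\begin{proof}
We may enlarge $K$, and replace $B$ by any neighbourhood of the generic
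point of $B_s$. In particular we may assume that $U=B_\eta$. Choose a
connected finite \'etale cover of $U$ over which the monodromy group of
$\calF$ is pro-$\ell$, and apply \cite[6.5]{deJ} to the normalisation
of $B$ in this cover. After enlarging $K$ we get an alteration
$\beta\colon B'\to B$, with $B'$ strictly semistable, such that
$\beta^*\calF$ has pro-$\ell$ monodromy. An alteration is finite over
points of codimension one. So after shrinking $B$ we may assume that
$\beta$ is finite, $\beta_\eta$ is \'etale, and $B'/S$ is smooth.

The sheaf $\beta^*\calF$ is tamely ramified along $B'_s$. By
Abhyankar's lemma $\Psi\beta^*\calF$ is a lisse sheaf. Its stalk at a
closed point $x$ is, as a Galois representation, the stalk of
$\beta^*\calF$ at the generic point of any unramified lift of $x$.
Hence $\Psi\beta^*\calF[b]$ is monodromy-pure. The same then holds for
its direct image by the finite map $\beta$, which contains
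$\Psi\calF[b]$ as a direct summand.
\end{proof}

\begin{prop}\label{prop:detect}
Assume $\WM(d)$. Let $Y$ be an $S$-scheme, and let $W/S$ be smooth with
geometrically irreducible fibres. Let $P$ be a geometric perverse sheaf
on $(Y\times_SW)_\eta$, with a source $Z$ of dimension
$\nu\le d+\dim W_\eta$. Then no defect of $\Psi P$ has support
dominating $W_{\bar s}$.

In particular, if $P$ is geometric on $Y_\eta$ with a source of
dimension $\le d$, then $\Psi P$ is monodromy-pure.
\end{prop}

\begin{proof}
The question is local on $Y$, and we may suppose that
$P=\pH^k(Rg_*\Lambda[\nu])$. Embedding an affine open subset of $Y$ in
a projective space and compactifying $Z$, we reduce to the case
$Y=\bbP^t_S$. Suppose that $A$ is a defect whose support $\Sigma$
dominates $W_{\bar s}$, and put $e=\dim\Sigma-\dim W_s$.

Choose an integer $c>1$ prime to $p$. Enlarge $K$ so that it contains
$\mu_c$, and fix a nontrivial character $\chi$ of $\mu_c$. Let $B$ be
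the scheme of tuples $(w,H_1,\dots,H_e,F)$, where $w\in W$, the $H_a$
are hyperplanes in $\bbP^t$, and $F$ is a form of degree $c$. Let
$J\subset\bbP^t\times B$ be defined by $x\in H_1\cap\dots\cap H_e$. Let
$\tilde J\to J$ be the finite cover $y^c=F(x)$, where $y$ is the fibre
coordinate on $\calO(1)$. We have projections
\[
\bbP^t\times W\xleftarrow{\ q\ }\tilde J\xrightarrow{\ \pi\ }B,
\]
and $\pi$ is projective. Locally on $\bbP^t$ the equation $y^c=F(x)$
can be solved for one coefficient of $F$. So $q$ is smooth, of relative
dimension $\delta=\dim B_s-\dim W_s-e$. For a complex $G$ on either
fibre of $\bbP^t\times W$, let $\calR(G)$ be the $\chi$-part of
$R\pi_*q^*G[\delta]$. The functor $\calR$ commutes with $\Psi$. On the
special fibre it takes pure complexes to pure complexes, raising
weights by $\delta$.

Moreover $\calR$ is $t$-exact. Indeed, the $\chi$-part of the direct
image of $q^*G$ on $J$ has zero stalks along $F(x)=0$. By duality it
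also has zero costalks there. It is therefore both the extension by
zero and the direct image of its restriction to $\{F(x)\ne0\}$. This
open set is affine over $B$, so Artin's theorem gives both bounds.

It follows that $\calR$ takes the kernels and cokernels of
\eqref{eq:Nh} for $\Psi P$ to those for $\Psi\calR(P)$. The inverse
image of $\Sigma$ in $J_{\bar s}$ is irreducible of dimension
$\dim B_s$, and dominates $B_{\bar s}$. Its generic fibre over
$B_{\bar s}$ is thus finite and nonempty, and lies in the locus where
$F(x)\neq0$ and $A$ is lisse. So $\calR(A)$ has nonzero generic stalk,
and $\Psi\calR(P)$ has a defect with support $B_{\bar s}$.

On the other hand, let $Z'$ be the fibre product of $Z$ and
$\tilde J_\eta$ over $(\bbP^t\times W)_\eta$. It is smooth of dimension
$\nu+\delta$. As $K$ has characteristic zero, the projective morphism
$\pi'\colon Z'\to B_\eta$ is smooth over a dense open subset, with
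fibres of dimension $\nu-\dim W_\eta-e\le d$. On this subset $\calR(P)$
is a direct summand of $R^a\pi'_*\Lambda[\dim B_\eta]$, where
$a+\dim B_\eta=\nu+k+\delta$. By $\WM(d)$ and Lemma \ref{lem:gauss},
$\Psi\calR(P)$ is generically monodromy-pure of weight $\nu+k+\delta$.
This is a contradiction.
\end{proof}

\begin{rem}
Proper direct image does not preserve monodromy-purity in general
(compare the question in \cite[\S1.4]{HZ}), so some geometric input is
needed above. Let $\calE/S$ be the Weierstrass model of a Tate curve
whose parameter is a uniformiser, and let $\gamma\in H^1(\calE,\Lambda)$
come from the loop in its special fibre. Let $\calF$ be the
corresponding lisse extension of $\Lambda$ by $\Lambda$. Then
$\Psi\calF[1]$ is monodromy-pure. But $H^1(\calE_{\bar K},\calF)$ is an
extension of $\Lambda$ by $\Lambda(-1)$, on which $N$ is necessarily
zero.
\end{rem}

\section{Hyperplane sections}

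Let $f\colon X\to Y$ be as in \S\ref{sec:weights}. Suppose that $X$ is
closed in $Y\times\bbP^r$ with $r\ge1$, and that $L=c_1(\calO(1))$.
Write $\check\bbP$ for the dual projective space. For $m\ge0$ put
$Y_m=Y\times\check\bbP^m$, and let $X_m\subset X\times\check\bbP^m$ be
the intersection of the $m$ universal hyperplanes. Then $X_m$ is a
$(\bbP^{r-1})^m$-bundle over $X$. Let $f_m\colon X_m\to Y_m$ be the
projection, and let $C^k_m$, $P^k_m$ be the associated perverse
sheaves.

Write $u\colon Y_{m+1}\to Y_m$ for the projection, and
$u^\dagger=u^*[r]$. Let $A$ be a perverse sheaf on $X_m$, or on either
of its fibres over $S$, and let $A'$ be its pullback to $X_{m+1}$,
shifted by $r-1$. If $A=\IC_{X_m}$ then $A'=\IC_{X_{m+1}}$. There are
restriction and Gysin maps
\[
u^\dagger\,\pH^{a}(Rf_{m*}A)\xrightarrow{\ \rho\ }
\pH^{a+1}(Rf_{m+1*}A')\xrightarrow{\ \gamma\ }
u^\dagger\,\pH^{a+2}(Rf_{m*}A)(1).
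\]
They commute with $L$, and $\gamma\rho=u^\dagger L$. The next lemma is
essentially \cite[5.4.11]{BBD}. We give a proof which does not use the
decomposition theorem.

\begin{lem}\label{lem:weak}
\begin{enumerate}
\item $\rho$ is an isomorphism for $a\le-2$, and $\gamma$ is an
  isomorphism for $a\ge0$.
\item For $a=-1$ the map $\rho$ is injective, and its cokernel has no
  nonzero subobject of the form $u^\dagger G$. The map $\gamma$ is
  surjective, and its kernel has no nonzero quotient of that form.
\end{enumerate}
\end{lem}

\begin{proof}
By duality it is enough to treat $\rho$. Let $U$ be the complement of
$X_{m+1}$ in $X_m\times\check\bbP$, and let $A_U$ be the pullback of
$A$ to $U$, shifted by $r$. The map $v\colon U\to Y_{m+1}$ is affine,
so $Rv_!A_U\in\pD^{\ge0}$. This proves (i). It also shows that for
$a=-1$ the map $\rho$ is injective, with cokernel contained in
$\pH^0(Rv_!A_U)$. Since $U\to X_m$ is an $\mathbb{A}^r$-bundle, we have
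$Ru_*Rv_!A_U=Rf_{m*}A(-r)[-r]$. So for $G$ perverse on $Y_m$,
\[
\Hom\bigl(u^\dagger G,\pH^0(Rv_!A_U)\bigr)
=\Hom\bigl(G,Rf_{m*}A(-r)[-2r]\bigr).
\]
This vanishes, because $Rf_{m*}A\in\pD^{\ge-r}$.
\end{proof}

\begin{prop}\label{prop:hyper}
Suppose that $\Psi\IC_{X_\eta}$ is monodromy-pure, and assume
$\WM(n-1)$. Then $\Psi P^k_m$ is monodromy-pure for all
$(m,k)\ne(0,0)$.
\end{prop}

\begin{proof}
First let $k=0$ and $m\ge1$. For $A$ perverse on the special fibre of
$X_{m-1}$, put $E(A)=\pH^0(Rf_{m*}A')$. Let $\mathcal{S}$ be the Serre
subcategory of perverse sheaves on $Y_{m,s}$ whose geometric
constituents are all pulled back from $Y_{m-1,\bar s}$. By Lemma
\ref{lem:weak}(i) and \cite[4.2.6.2]{BBD}, the other perverse
cohomology sheaves of $Rf_{m*}A'$ lie in $\mathcal{S}$. So $E$ is exact
modulo $\mathcal{S}$. It also preserves purity, raising weights by
$r-1$. Therefore, modulo $\mathcal{S}$, it commutes with $\gr^W$ up to
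this shift.

Now $\Psi P^0_m=E(\Psi\IC_{X_{m-1,\eta}})$, and
$\Psi\IC_{X_{m-1,\eta}}$ is monodromy-pure by smooth base change. Hence
every defect of $\Psi P^0_m$ is a pullback along the last factor
$\check\bbP$. By symmetry it is a pullback along each of the $m$
factors, so its support dominates $\check\bbP^m_{\bar s}$. But $P^0_m$
has a source of dimension $n+m(r-1)\le(n-1)+mr$, namely the pullback to
$X_m$ of a resolution of $X_\eta$. Proposition \ref{prop:detect}, with
$W=\check\bbP^m$, shows that there is no such defect.

Next let $k>0$ and $m\ge0$. On the generic fibre
$\gamma^k\rho^k=L^k$ is an isomorphism. So the pullback of $P^{-k}_m$
to $Y_{m+k}$ is a direct summand of $P^0_{m+k}$. Thus $\Psi P^{-k}_m$
is monodromy-pure, and so is $\Psi P^k_m\simeq\Psi P^{-k}_m(-k)$.
\end{proof}

\begin{thm}\label{thm:forward}
Assume $\WM(d)$. Let $f\colon X\to Y$ be a projective $S$-morphism,
with $X$ integral and flat over $S$.
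\begin{enumerate}
\item If $\dim X_\eta\le d$, then $\HL(f)$ and $\DT(f)$ hold.
\item If $X$ is strictly semistable and $\dim X_\eta\le d+1$, then
  $\HL(f)$ holds, and $Rf_*\Lambda$ is the direct sum of its shifted
  perverse cohomology sheaves.
\end{enumerate}
In particular, {\rm(i)} and {\rm(ii)} hold unconditionally for $d=2$.
\end{thm}

\begin{proof}
In both cases $\Psi\IC_{X_\eta}$ is monodromy-pure; in case (i) this is
Proposition \ref{prop:detect}. The statement $\HL(f)$ is local on $Y$,
and we may replace $L$ by a multiple. So to prove it we may use the
notation of this section. By Proposition \ref{prop:hyper} and Lemma
\ref{lem:split},
\[
C^k_m=j_{!*}(P^k_m[1])\oplus i_*T^k_m
\qquad\text{for }(m,k)\ne(0,0),
\]
with $T^k_m$ pure. There are no nonzero morphisms, in either direction,
between an intermediate extension $j_{!*}$ and an object supported on
the special fibre. So $L$, $\rho$ and $\gamma$ respect these
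decompositions.

We show by induction on $k\ge1$ that $L^k\colon C_m^{-k}\to C_m^k(k)$
is an isomorphism for all $m$. Let $k=1$. On the first summands the
assertion follows from hard Lefschetz on the generic fibre. On the
second summands $u^\dagger L$ is the composite
\[
u^\dagger T^{-1}_m\xrightarrow{\ \rho\ }T^0_{m+1}
\xrightarrow{\ \gamma\ }u^\dagger T^1_m(1).
\]
By Lemma \ref{lem:weak}(ii), these maps identify the outer terms with
the largest subobject and the largest quotient of $T^0_{m+1}$ which are
pulled back from $Y_{m,s}$. The formation of these commutes with
extension to $\bar s$ \cite[4.2.6]{BBD}. Over $\bar s$ the pure sheaf
$T^0_{m+1}$ is semisimple \cite[5.3.8]{BBD}, so the composite is an
isomorphism. For $k\ge2$ we have $u^\dagger L^k=\gamma L^{k-1}\rho$,
with $L^{k-1}$ acting on $C_{m+1}^{1-k}$. All three factors are
isomorphisms, by induction and Lemma \ref{lem:weak}(i).

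This proves $\HL(f)$, and Deligne's criterion then gives
$C\simeq\bigoplus C^k[-k]$ on all of $Y$. In case (i), Proposition
\ref{prop:detect} shows that Lemma \ref{lem:split} applies to every
$C^k$, including $C^0$. Both $P^k$ and the pure sheaf $T^k$ decompose
by supports, the latter by \cite[5.3.11]{BBD}. So $\DT(f)$ holds.
Finally, $\WM(2)$ is known \cite{RZ,deJ}.
\end{proof}

\section{Passage to the square}

For the converse we first isolate the linear algebra. A
\emph{Lefschetz complex} is a finite-dimensional bigraded vector space
$V=\bigoplus V^a_h$ with commuting operators
\[
d\colon V^a_h\to V^{a+1}_{h-1},\qquad
N\colon V^a_h\to V^a_{h-2},\qquad
L\colon V^a_h\to V^{a+2}_h,
\]
such that $d^2=0$ and $N^h\colon V^a_h\to V^a_{-h}$ is bijective for
$h\ge0$. We also require a perfect pairing
$V^a_h\times V^{-a}_{-h}\to\Lambda$ which is a morphism of complexes,
and for which $N$ is skew-adjoint and $L$ is self-adjoint.

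Tensor products are formed with the sign rule in $a$, the three
operators acting as derivations. We say that $H^a(V)$ is \emph{pure} if
$N^h\colon H^a(V)_h\to H^a(V)_{-h}$ is bijective for all $h\ge0$. Let
$\Sp_r$ be the Lefschetz complex in degree $a=0$ which consists of one
Jordan string for $N$ of length $r$, with $d=L=0$.

Put
\[
\tau^a(V)=V^a_0\cap\ker N\cap\im d .
\]
This is the annihilator of $V_0^{-a}\cap(\ker d+\im N)$. Consider the
condition
\begin{equation}\label{eq:H}
L\colon\tau^0(V)\to\tau^2(V)\quad\text{is surjective.}
\end{equation}
It passes to direct summands stable under $d$, $N$ and $L$.

\begin{prop}\label{prop:square}
Let $V$ be a Lefschetz complex. Assume:
\begin{enumerate}
\item[(a)] $H^{-1}(V)$ is pure, and $L\colon H^{-1}(V)\to H^1(V)$ is
  bijective;
\item[(b)] $V\otimes\Sp_2$ and $V\otimes V$ satisfy \eqref{eq:H}.
\end{enumerate}
If $\beta\in H^0(V)_1$ and $N\beta=L\beta=0$, then $\beta=0$.
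\end{prop}

\begin{proof}
We first find a cocycle $b\in V^0_1$ representing $\beta$ with
$N^2b=Lb=0$. Start with any representative $b$, and write $Nb=dx$ with
$x\in V^{-1}_0$. We can write $x=x_0+Ny$ with $Nx_0=0$. Replacing $b$
by $b-dy$, we get $Nb=dx_0$, and so $N^2b=0$.

Let $e_1$ and $e_{-1}=Ne_1$ be a basis of $\Sp_2$. The map
\[
v\mapsto v\otimes e_{-1}-Nv\otimes e_1
\]
identifies $V^a_1\cap\ker N^2\cap\im d$ with $\tau^a(V\otimes\Sp_2)$,
compatibly with $L$. Now $Lb$ is a coboundary killed by $N^2$. So by
(b) we have $Lb=Lb'$ for some coboundary $b'\in V^0_1$ killed by $N^2$.
We replace $b$ by $b-b'$.

Next we find $\xi\in V^{-1}_0$ and $\theta\in V^0_1$ such that
\begin{equation}\label{eq:xi}
d\xi=Nb,\qquad N\xi=0,\qquad L\xi=d\theta.
\end{equation}
Observe that if $x\in V^{-1}_0$ and $Nx$ is a coboundary, then $x$ can
be changed by a coboundary so that $Nx=0$. This is because
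$N\colon V^{-2}_1\to V^{-2}_{-1}$ is bijective.

Choose $\xi$ with $d\xi=Nb$. Then $N\xi$ is a cocycle, since $N^2b=0$.
By (a) the map $N\colon H^{-1}(V)_0\to H^{-1}(V)_{-2}$ is surjective.
So we may change $\xi$ by a cocycle to make $N\xi$ a coboundary, and
then, by the observation, to make it zero. Now $L\xi$ is a cocycle,
since $Lb=0$, and it is killed by $N$. By (a) its class is $L[z]$ for a
cocycle $z\in V^{-1}_0$ with $N[z]=0$. By the observation we may take
$Nz=0$. Replacing $\xi$ by $\xi-z$ gives \eqref{eq:xi}.

Suppose that $\beta\ne0$. Then $\xi\notin\ker d+\im N$. Indeed,
otherwise $Nb=Ndy$ for some $y\in V^{-1}_2$, and then $b=dy$ because
$N$ is injective on $V^0_1$. So there is a $c\in\tau^1(V)$ with
$\langle\xi,c\rangle=1$. Then $c\otimes c\in\tau^2(V\otimes V)$, and by
(b) we have $c\otimes c=Lw$ for some $w\in\tau^0(V\otimes V)$. Thus
\begin{equation}\label{eq:pair}
\pm1=\langle\xi\otimes\xi,Lw\rangle
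=\langle L\xi\otimes\xi+\xi\otimes L\xi,\,w\rangle .
\end{equation}
However, \eqref{eq:xi} gives
\begin{align*}
d(\xi\otimes L\xi)&=Nb\otimes L\xi=N(b\otimes L\xi)=dN(b\otimes\theta),\\
-d(L\xi\otimes\xi)&=L\xi\otimes Nb=N(L\xi\otimes b)=dN(\theta\otimes b).
\end{align*}
So $\xi\otimes L\xi$ and $L\xi\otimes\xi$ both lie in $\ker d+\im N$,
which is orthogonal to $w$. This contradicts \eqref{eq:pair}.
\end{proof}

Now let $X$ be a fibre product over $S$ of finitely many schemes, each
of which is either projective and strictly semistable with
geometrically connected generic fibre, or the model $\calE$ of a Tate
curve used above. Then $X$ is integral and flat, with smooth generic
fibre, of dimension $n$ say. Let $L$ be the sum of ample classes on the
factors. By the K\"unneth formula $Q=\Psi\Lambda[n]$ is monodromy-pure,
and $I$ acts on it unipotently. Ignoring Tate twists, put
\[
V(X)^a_h=H^a(X_{\bar s},\gr^W_{n+h}Q).
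\]
This space is pure of weight $n+a+h$. With the first differential of
the weight spectral sequence and the pairing given by Verdier duality,
$V(X)$ is a Lefschetz complex. For strictly semistable $X$ it is the
$E_1$ term of Rapoport and Zink. The spectral sequence degenerates at
$E_2$ for reasons of weight, so
\[
H^a(V(X))_h=\gr^W_{n+a+h}H^{n+a}(X_{\bar K}).
\]
Moreover $V(X)$ is the tensor product of the complexes of the factors.

The complex $V(\calE)$ has four nonzero pieces, namely $V^{\pm1}_0$ and
$V^0_{\pm1}$, each of dimension one. As $H^*(\calE_{\bar K})$ has
dimension four, $d=0$. So $\Sp_2$ is a direct summand of $V(\calE)$.

\begin{lem}\label{lem:H}
Take $f$ to be the structure morphism $X\to S$. If
$L\colon C^{-1}\to C^1(1)$ is surjective, then $V(X)$ satisfies
\eqref{eq:H}.
\end{lem}

\begin{proof}
By \eqref{eq:stalks} we have $i^*\IC_X=(\ker N)[1]$, where
$\ker N\subset Q$. So \eqref{eq:T} gives
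\[
H^0(i^*C^{a-1})=\ker\bigl(H^a(X_{\bar s},\ker N)\to
H^a(X_{\bar s},Q)\bigr).
\]
The graded pieces of $\ker N$ are the kernels of $N$ on the graded
pieces of $Q$, and are direct summands of them \cite[1.6]{Weil2}. The
weight spectral sequence of $\ker N$ therefore has as its first term
the subcomplex $\ker N\subset V(X)$. This subcomplex vanishes for
$h>0$. Hence
\[
\gr^W_{n+a}H^a(X_{\bar s},\ker N)=V(X)^a_0\cap\ker N\cap\ker d,
\]
and so $\gr^W_{n+a}H^0(i^*C^{a-1})=\tau^a(V(X))$. The functor $H^0i^*$
is right exact on perverse sheaves and $\gr^W$ is exact, so the lemma
follows.
\end{proof}

\begin{thm}\label{thm:main}
Fix $p$ and $\ell$. The following are equivalent, where $K$ runs over
all finite extensions of $\Q_p$.
\begin{enumerate}
\item The weight-monodromy conjecture holds for all smooth proper
  $K$-schemes.
\item $\DT(f)$ holds for every projective $S$-morphism $f\colon X\to Y$
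  with $X$ integral and flat over $S$.
\item $\HL(f)$ holds for every such $f$.
\item Whenever $f\colon X\to S$ is projective and flat, with $X$
  integral, $X_\eta$ smooth and $L$ ample, the map
  \[
  L\colon\pH^{-1}(Rf_*\IC_X)\to\pH^1(Rf_*\IC_X)(1)
  \]
  is surjective.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorem \ref{thm:forward}, (i) implies (ii) and (iii). By Lemma
\ref{lem:DT}, (ii) implies (i), and clearly (iii) implies (iv).

Assume (iv). We prove $\WM(n)$ by induction on $n$, the case $n=0$
being trivial. Let $X/S$ be projective and strictly semistable, with
geometrically connected generic fibre of dimension $n$, and put
$V=V(X)$. By hard Lefschetz on the generic fibre, for $a\ne0$ the group
$H^{n+a}(X_{\bar K})$ is, up to twist, a direct summand of the
cohomology of a smooth hyperplane section. So $H^a(V)$ is pure for
$a\ne0$. We have $H^0(V)=\Pi\oplus LH^{-2}(V)$, where $\Pi$ is the
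kernel of $L$, and it remains to show that $\Pi$ is pure.

Suppose that it is not. Since $\Pi$ is self-dual, it has as a direct
summand a Jordan string for $N$, of length $l$ say, whose degrees $h$
are centred at an integer $c\ge1$. Put $r=l+c-1$ and
$V'=V\otimes\Sp_r$. By the Clebsch-Gordan formula, $\Pi\otimes\Sp_r$
contains a string of length $r-l+1=c$ centred at $c$. The lowest vector
of this string is a nonzero class $\beta\in H^0(V')_1$ with
$N\beta=L\beta=0$.

Since $H^a(V')=H^a(V)\otimes\Sp_r$, the complex $V'$ satisfies
hypothesis (a) of Proposition \ref{prop:square}. Also $\Sp_r$ is a
direct summand of $\Sp_2^{\otimes(r-1)}$. So $V'\otimes\Sp_2$ and
$V'\otimes V'$ are direct summands of
\[
V(X\times_S\calE^{r})\qquad\text{and}\qquad
V(X\times_SX\times_S\calE^{2r-2})
\]
respectively. By (iv) and Lemma \ref{lem:H}, hypothesis (b) holds as
well. Proposition \ref{prop:square} now gives $\beta=0$, a
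contradiction.
\end{proof}

\end{document}
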